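\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\J}{\mathcal J}
\newcommand{\Pone}{\mathcal P_1}
\newcommand{\bx}{\mathbf x}
\allowdisplaybreaks

\title{Exact calibration of stochastic integral processes\\ to jump-diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the existence of calibrated local stochastic volatility models, with or without jumps. Let $X^*$ be a one-dimensional jump-diffusion with measurable, locally elliptic coefficients and bounded jump intensity. For any positive integrable variance and intensity factors, we construct a weak solution $X$ of the McKean--Vlasov equation in which each factor is divided by its conditional expectation given $X_t$, such that $X_t$ and $X^*_t$ have the same law at all times. The factors need not be bounded, Markovian or semimartingales, and their correlation with the driving Brownian motion is arbitrary. The proof combines compensated compactness with a rigidity property of size-biased random measures.
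\end{abstract}

\section{Introduction}

Wasserstein bounds between an It\^o process and a jump-diffusion were obtained by Breton and Privault \cite{bp}, in terms of the gap between the characteristics of the two processes. For example, let $dX_t=\sigma_t\,dB_t$ and $dX^*_t=\sigma^*(t,X^*_t)\,dB_t$ start from the same point, with $\sigma^*$ smooth. Theorem~3.3 of \cite{bp} then gives
\begin{equation}\label{bpbound}
d_W(X_T,X^*_T)\le C\left(\E\left[\int_0^T\big|\sigma_t^2-\sigma^*(t,X_t)^2\big|\,dt\right]\right)^{1/2}
\end{equation}
as long as the right-hand side stays bounded, and it has further terms for drifts and jumps. This quantifies the comparison between stochastic and local volatility made in \cite{ejs}. The proof uses the backward Kolmogorov equation, in which $\sigma_t^2$ is only tested against functions of $(t,X_t)$. The distance is therefore zero as soon as
\begin{equation}\label{gy}
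\E[\sigma_t^2\mid X_t]=\sigma^*(t,X_t)^2,
\end{equation}
in agreement with the mimicking theorem of \cite{gyongy} and its extensions \cite{bs,ll1}.

This paper is about the inverse question. Given a variance process $(V_t)_{t\in[0,T]}$, is there a deterministic function $\ell$ for which the choice $\sigma_t^2=\ell(t,X_t)^2V_t$ makes the distance vanish at all times? In view of \eqref{gy}, one has to solve
\begin{equation}\label{lsv}
dX_t=\sigma^*(t,X_t)\sqrt{\frac{V_t}{\E[V_t\mid X_t]}}\;dB_t .
\end{equation}
When $\sigma^*$ is the local volatility of Dupire \cite{dupire}, this is the calibration equation of local stochastic volatility models \cite{lipton}, which is routinely solved numerically by the particle method of \cite{ghl}. The existence of a solution is a well-known open problem, see \cite{jz,lsz,fjwz}. The difficulty is that conditional expectations are not continuous under convergence in law, and that this discontinuity sits in the second-order coefficient.

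Several cases have been settled. A short-time perturbative result is given in \cite{at}. Global existence is proved in \cite{jz} for factors with finitely many values, under a condition on their range, and strong well-posedness is obtained in \cite{mustapha} in a related setting. Stationary solutions are constructed in \cite{lsz}, and an existence result under restrictions on the parameters is proved in \cite{djete}. Regularized and time-discrete equations are studied in \cite{bbbs,fjwz}, and pure jump processes in \cite{ll2}. To our knowledge, no existence result for \eqref{lsv} covers the unbounded factors used in practice, or non-Markovian ones.

\medskip

Let $(X^*_t)_{t\in[0,T]}$ be a jump-diffusion with generator $\A_t+\J_t$, where
\begin{align*}
\A_tf(x)&=b(t,x)f'(x)+\tfrac12a(t,x)f''(x),\\
\J_tf(x)&=c(t,x)f'(x)+\int_\R\big(f(x+y)-f(x)\big)\,\nu^*(t,x,dy).
\end{align*}
We assume that
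\begin{itemize}
\item the coefficients are measurable, with linear growth of $\sqrt a$, $b$, $c$ and of the jump sizes;
\item $a$ is locally bounded away from zero and the jump intensity is bounded.
\end{itemize}
Given a variance factor $V$ and an intensity factor $\Lambda$, we look for a process
\begin{equation}\label{main}
X_t=X_0+\int_0^t\big(R^V_sb+R^\Lambda_sc\big)(s,X_s)\,ds+\int_0^t\sqrt{R^V_sa(s,X_s)}\,dB_s+\sum_{s\le t}\Delta X_s,
\end{equation}
whose jump measure has compensator $R^\Lambda_s\,\nu^*(s,X_{s^-},dy)\,ds$, where
\begin{equation}\label{ratios}
R^V_t:=\frac{V_t}{\E[V_t\mid X_t]},\qquad R^\Lambda_t:=\frac{\Lambda_t}{\E[\Lambda_t\mid X_t]} .
\end{equation}

In Theorem~\ref{thm} we show that \eqref{main}--\eqref{ratios} has a weak solution with
\[
d_W(X_t,X^*_t)=0,\qquad t\in[0,T],
\]
for \emph{all} progressively measurable factors such that
\begin{equation}\label{only}
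V_t>0,\quad \Lambda_t>0\quad dt\otimes d\PP\text{-a.e.},\qquad \E\left[\int_0^T(V_t+\Lambda_t)\,dt\right]<\infty .
\end{equation}
There is no condition on the range or regularity of the factors, on their correlation with $B$, or on the horizon. The factors may also depend continuously on the past of $X$. In particular, the Heston, SABR, Bergomi and rough Bergomi models can be calibrated exactly, whatever their parameters. We do not address uniqueness or strong existence.

\medskip

The proof shows that conditional laws are compact along approximate solutions. Let $\pi_n(t,x)$ be the law of $V_t$ given $X_t=x$ for the $n$-th approximation, and let $\pi_n^V(dv)$ be its size-biased version, proportional to $v\,\pi_n(dv)$. The forward equation equates a time derivative of $\pi_n$ with a second space derivative of $\pi_n^V$, up to weights and lower-order terms. By the div--curl lemma of Murat and Tartar \cite{murat,tartar}, the symmetric product
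\[
\pi_n^V\otimes\pi_n+\pi_n\otimes\pi_n^V
\]
is then weakly continuous. The main new step is Lemma~\ref{rigid}, which shows that this property rules out all oscillations of $\pi_n$, whatever the range of $V$. Reducing a Young measure to a Dirac mass in this way is the strategy of \cite{tartar,diperna} for conservation laws. The argument uses no derivative of the factor, and all the densities involved are dominated by the density of $X^*_t$. This is why \eqref{only} suffices.

Section~\ref{s2} contains the assumptions and the notion of solution. The existence theorem is proved in Section~\ref{s3} and applied to volatility models in Section~\ref{s4}. Two analytic lemmas are proved in the Appendix.

\section{Preliminaries and notations}\label{s2}

We fix a filtered probability space $(\Omega,\F,(\F_t)_{t\in[0,T]},\PP)$ satisfying the usual conditions, an $(\F_t)$-Brownian motion $B$, and an initial value $\xi\in L^2(\F_0)$.

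\subsubsection*{The target jump-diffusion}

\noindent{\bf Assumption (A).} {\em The functions $a,b,c$ and the kernel $\nu^*$ on $\R\setminus\{0\}$ are Borel. For some $K>0$,
\[
\nu^*(t,x,\R)\le K,\qquad \big(a+b^2+c^2\big)(t,x)+\int_\R y^2\,\nu^*(t,x,dy)\le K(1+x^2),
\]
and $\inf_{[0,T]\times[-L,L]}a>0$ for every $L>0$.}

\medskip

Let $X^*$ be any solution of the martingale problem for $\A_t+\J_t$ such that $X^*_0$ has the law of $\xi$. We write $\mu_t$ for the law of $X^*_t$, and
\[
M(dt,dx):=\mu_t(dx)\,dt .
\]
Gronwall's lemma bounds the second moments of $\mu_t$, so $a$, $b$, $c$ and $\int|y|\,\nu^*(\cdot,dy)$ belong to $L^1(M)$. By Lemma~\ref{density}, $M$ has a locally square-integrable density $\mu(t,x)$. By mollification, the forward equation
\begin{equation}\label{fp}
\frac d{dt}\int f\,d\mu_t=\int(\A_tf+\J_tf)\,d\mu_t
\end{equation}
therefore holds for every bounded $f$ with a bounded Lipschitz derivative.

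We use the superposition principle of \cite{rxz} in the following form. If the coefficients of an operator $\A_t+\J_t$ satisfy (A), then every weakly continuous curve of probability measures that solves \eqref{fp} for $f\in C_c^\infty(\R)$ is the curve of marginals of a solution of the martingale problem.

\subsubsection*{Factors and calibrated solutions}

Let $\DD$ be the Skorokhod space of real c\`adl\`ag paths $\bx$ on $[0,T]$, with canonical process $X$ and natural filtration $(\D_t)$. Let $U:=(0,\infty)^2$, with generic point $\theta=(v,\lambda)$. A \emph{factor} is a $U$-valued process $\Theta=(V,\Lambda)$ on $\Omega\times\DD$ that is progressively measurable for $(\F_t\otimes\D_t)$.

\medskip
\noindent{\bf Assumption (F).} {\em There are measurable processes $\underline V,\overline V$ on $\Omega$ such that
\[
0<\underline V_t(\omega)\le V_t(\omega,\bx),\ \Lambda_t(\omega,\bx)\le\overline V_t(\omega),\qquad \E\left[\int_0^T\overline V_t\,dt\right]<\infty .
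\]
For almost every $\omega$, the map $\bx\mapsto\Theta_\cdot(\omega,\bx)$ is continuous from $\DD$ to $L^1([0,T];\R^2)$.}

\medskip

If $\Theta$ does not depend on $\bx$, then (F) is the same as \eqref{only}, after a modification on a $dt\otimes d\PP$-null set.

\begin{defn}\label{def}
A calibrated solution for $\Theta$ is a probability measure $\overline\PP(d\omega,d\bx)=\PP(d\omega)\kappa(\omega,d\bx)$ on $\Omega\times\DD$ such that:
\begin{enumerate}
\item[(i)] $\kappa(\cdot,H)$ is $\F_t$-measurable for all $t$ and all $H\in\D_t$;
\item[(ii)] $X_0=\xi$, and $X_t$ has law $\mu_t$ for all $t\in[0,T]$;
\item[(iii)] $X$ satisfies \eqref{main}--\eqref{ratios}, with the stated jump compensator, in the usual augmentation of $(\F_t\otimes\D_t)$.
\end{enumerate}
\end{defn}

Condition (i) says that the extension is non-anticipative. It implies that $(\F_t)$-martingales remain martingales, so that $B$ remains a Brownian motion. The conditional expectations in \eqref{ratios} are taken under $\overline\PP$, in jointly measurable versions.

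For $\alpha,\gamma\in\R$, set
\[
\psi^\A:=i\alpha b-\tfrac12\alpha^2a,\qquad \psi^\J:=i\alpha c+\int_\R(e^{i\alpha y}-1)\,\nu^*(\cdot,dy),
\]
and
\begin{equation}\label{Y}
Y_t:=e^{i\alpha X_t+i\gamma B_t}-\int_0^te^{i\alpha X_s+i\gamma B_s}\Big(R^V_s\psi^\A+R^\Lambda_s\psi^\J-\alpha\gamma\sqrt{R^V_sa}-\tfrac12\gamma^2\Big)(s,X_s)\,ds .
\end{equation}
Under (ii) the integrand is integrable, because $R^V_s$ and $R^\Lambda_s$ have conditional mean one given $X_s$. Given (i) and (ii), condition (iii) holds if and only if $Y$ is a martingale for all $\alpha,\gamma$. Indeed, by Theorem~II.2.42 of \cite{js} this property identifies the characteristics of $(X,B)$, and these show that $X^c-\int\sqrt{R^Va}\,dB$ has zero bracket.

\subsubsection*{Convergence of measures}

We recall the stable convergence of \cite{jm}. Consider measures on the product of a measurable space and a Polish space, with a fixed finite first marginal and tight second marginals. Then, along a subsequence, there is a limit measure to which the integrals of all bounded measurable functions, continuous in the second variable, converge. Continuity almost everywhere for the limit measure is enough. When the measures are carried by graphs of maps, the disintegration of the limit is the Young measure of the subsequence. If it is almost everywhere a Dirac mass, the maps converge in measure.

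Let $\Pone$ be the set of probability measures $\pi$ on $U$ with finite means
\[
m^V(\pi):=\int v\,d\pi,\qquad m^\Lambda(\pi):=\int\lambda\,d\pi .
\]
It is a Polish space for the weak convergence of $(1+v+\lambda)\pi$. We write $\pi(\varphi)=\int\varphi\,d\pi$. The size-biased measures
\[
\pi^V:=\frac{v}{m^V(\pi)}\,\pi,\qquad \pi^\Lambda:=\frac{\lambda}{m^\Lambda(\pi)}\,\pi
\]
depend continuously on $\pi\in\Pone$, for weak convergence.

\begin{defn}\label{comp}
Let $I\subset(0,T)$ be an open interval. Two uniformly bounded sequences of pairs of functions $(F_n,G_n)$ and $(F_n',G_n')$ on $I\times\R$ are compensated if
\[
F_nG_n'+G_nF_n'\longrightarrow FG'+GF'\qquad\text{weak-$*$ in }L^\infty(M)
\]
along every subsequence on which $F_n,G_n,F_n',G_n'$ have weak-$*$ limits $F,G,F',G'$.
\end{defn}

This property is stable under approximation. Suppose that for each $\varepsilon>0$ the given sequences are, for large $n$, within $\varepsilon$ in $L^1(M)$ of compensated sequences whose uniform bound does not depend on $\varepsilon$. Then they are compensated. To see this, pass to a subsequence on which all functions and products converge, and note that each weak-$*$ limit changes by $O(\varepsilon)$ in $L^1(M)$.

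\section{Calibration of stochastic integral processes}\label{s3}

Assumption (A) is in force throughout. We first prove a compactness criterion for conditional laws. It is then used twice: to solve the problem for a factor that is constant in time, and to remove this restriction.

\begin{lemma}[Rigidity]\label{rigid}
Let $\pi$ be a random element of $\Pone$, and set $\bar\pi:=\E[\pi]$ and $\hat\pi:=\E[\pi^V]$. If
\begin{equation}\label{commut}
\E\big[\pi^V\otimes\pi+\pi\otimes\pi^V\big]=\hat\pi\otimes\bar\pi+\bar\pi\otimes\hat\pi
\end{equation}
as measures on $U\times U$, then $\pi=\bar\pi$ almost surely.
\end{lemma}

\begin{proof}
Since $\pi^V\ll\pi$, we have $\hat\pi\ll\bar\pi$. Write $\hat\pi=vw\,\bar\pi$, where $w:U\to[0,\infty)$ satisfies $\int vw\,d\bar\pi=1$. We denote the second point of $U\times U$ by $\theta'=(v',\lambda')$, and put $w=w(\theta)$, $w'=w(\theta')$. The measure inside the expectation in \eqref{commut} is $(v+v')\,\pi\otimes\pi/m^V(\pi)$. Dividing by $v+v'$ gives
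\begin{equation}\label{divided}
\E\left[\frac{\pi\otimes\pi}{m^V(\pi)}\right]=\frac{vw+v'w'}{v+v'}\;\bar\pi\otimes\bar\pi .
\end{equation}
The first marginal of the left-hand side is $\E[\pi/m^V(\pi)]=\hat\pi/v=w\bar\pi$. Comparing first marginals, we find
\[
\int_U\frac{v'}{v+v'}\,(w'-w)\,\bar\pi(d\theta')=0\qquad\text{for $\bar\pi$-a.e. }\theta .
\]
Multiply by $v\arctan w$, integrate against $\bar\pi(d\theta)$, and symmetrize in $(\theta,\theta')$. The integrals converge absolutely, since
\[
\frac{vv'}{v+v'}\,(w+w')\le vw+v'w' .
\]
We obtain
\[
\iint\frac{vv'}{v+v'}\,(w-w')(\arctan w-\arctan w')\,\bar\pi(d\theta)\bar\pi(d\theta')=0 .
\]
The integrand is nonnegative and vanishes only where $w=w'$. Hence $w$ is $\bar\pi$-a.e.\ constant, and the right-hand side of \eqref{divided} is the finite measure $w\,\bar\pi\otimes\bar\pi$. For a bounded Borel function $\varphi$ with $\bar\pi(\varphi)=0$, integrating $\varphi\otimes\varphi$ gives
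\[
\E\big[\pi(\varphi)^2/m^V(\pi)\big]=0 .
\]
Thus $\pi(\varphi)=0$ almost surely. Countably many such $\varphi$ determine $\pi$.
\end{proof}

\begin{prop}[Compactness]\label{compact}
Let $\pi_n:I\times\R\to\Pone$ be Borel maps such that the measures $(1+v+\lambda)\int\pi_n\,dM$ on $U$ are bounded and tight. Assume that the sequences
\[
\big(\pi_n(\varphi),\pi^V_n(\varphi)\big)\quad\text{and}\quad\big(\pi_n(\varphi'),\pi^V_n(\varphi')\big)
\]
are compensated for all bounded Lipschitz functions $\varphi,\varphi'$ on $U$. Then a subsequence of $(\pi_n)$ converges in $M$-measure to a map $\pi:I\times\R\to\Pone$.
\end{prop}

\begin{proof}
By tightness, there is a function $\Psi\ge1$ with compact sublevel sets in $U$ such that
\[
\sup_n\int\pi_n\big((1+v+\lambda)\Psi\big)\,dM<\infty .
\]
The sublevel sets of $\pi\mapsto\pi((1+v+\lambda)\Psi)$ are compact in $\Pone$. By Markov's inequality, the images of $M$ under $\pi_n$ are tight, so a subsequence has a Young measure $\mathcal Y_{t,x}$ on $\Pone$.

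The functions $\pi\mapsto\pi(\varphi)$ and $\pi\mapsto\pi^V(\varphi)$ are bounded and continuous. Their weak-$*$ limits along $\pi_n$, and those of their products, are therefore their averages under $\mathcal Y_{t,x}$. Let $\varphi,\varphi'$ run through a countable measure-determining family of bounded Lipschitz functions that is closed under products. The hypothesis says that, for $M$-a.e.\ $(t,x)$, a random measure with law $\mathcal Y_{t,x}$ satisfies \eqref{commut}. By Lemma~\ref{rigid}, $\mathcal Y_{t,x}$ is a Dirac mass.
\end{proof}

Next we solve the forward equation for a factor that is constant in time and takes finitely many values.

\begin{prop}[Frozen factors]\label{frozen}
Let $0\le s<s'\le T$, let $U_0\subset U$ be finite, and let $p_\theta(s)$, $\theta\in U_0$, be nonnegative measures with sum $\mu_s$. There are a Borel map $(t,x)\mapsto\pi_{t,x}$, with values in the probability measures on $U_0$, and weakly continuous curves $(p_\theta(t))_{t\in[s,s']}$ of constant mass, such that:
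\begin{enumerate}
\item[a)] $\sum_\theta p_\theta(t)=\mu_t$ for all $t$, and $p_\theta(t,dx)=\pi_{t,x}(\theta)\,\mu_t(dx)$ for a.e.\ $t$;
\item[b)] $p_\theta$ solves the forward equation of the operator
\[
\mathcal L^\theta_t:=\frac{v}{m^V(\pi_{t,x})}\,\A_t+\frac{\lambda}{m^\Lambda(\pi_{t,x})}\,\J_t .
\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a finite grid on which the marginals are exact.}
We take a sequence of meshes $h\to0$ and integers $N$ with $Nh\to\infty$ so slowly that
\begin{equation}\label{mesh}
h\,\frac{\sup(|b|+|c|)}{\inf a}\longrightarrow0,
\end{equation}
the supremum and infimum being over $[0,T]\times[-(N+1)h,(N+1)h]$. Let $Q_i:=[(i-\frac12)h,(i+\frac12)h)$, and let $\beta$ be the threefold convolution of ${\bf 1}_{[-1/2,1/2]}$. A vector $f=(f_i)_{|i|\le N}$ is extended to $\mathbb Z$ by its two end values, and we set
\[
\mathsf Sf(x):=\sum_{j\in\mathbb Z}f_j\,\beta(x/h-j)=:\sum_{|i|\le N}f_i\,\beta_i(x).
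\]
The functions $\beta_i$ are nonnegative, have sum one, and satisfy $\beta_i\ge1/2$ on $Q_i$. The spline $\mathsf Sf$ has a Lipschitz derivative, which vanishes outside $\bigcup_{|i|\le N}Q_i$. For $x=(i+\tau)h\in Q_i$,
\begin{align*}
(\mathsf Sf)'(x)&=\big(\tfrac12+\tau\big)\frac{f_{i+1}-f_i}h+\big(\tfrac12-\tau\big)\frac{f_i-f_{i-1}}h,\\
(\mathsf Sf)''(x)&=\frac{f_{i+1}-2f_i+f_{i-1}}{h^2}.
\end{align*}
Define $\mu^i_t:=\int\beta_i\,d\mu_t$ and
\begin{align*}
\mathsf A_if&:=\int_{Q_i}\A_t(\mathsf Sf)\,d\mu_t,\\
\mathsf J_if&:=\int_{Q_i}c\,(\mathsf Sf)'\,d\mu_t+\iint\beta_i(x)\big(\mathsf Sf(x+y)-f_i\big)\,\nu^*(t,x,dy)\,\mu_t(dx).
\end{align*}
Applying \eqref{fp} to $\mathsf Sf$ gives
\begin{equation}\label{gridfp}
\frac d{dt}\sum_if_i\,\mu^i_t=\sum_i(\mathsf A_if+\mathsf J_if).
\end{equation}

Both $\mathsf A_if$ and $\mathsf J_if$ are linear combinations of the differences $f_j-f_i$. Since $\mu_t(Q_i)\le2\mu^i_t$, their coefficients are bounded by $C_{h,N}\,\mu^i_t$. Negative coefficients come only from the drifts, and only for $j=i\pm1$. Fix $C_0$ larger than all ratios $v/v'$ and $\lambda/\lambda'$ in $U_0$. By \eqref{mesh}, for small $h$ all coefficients of $\varrho\,\mathsf A_i+\varrho'\,\mathsf J_i$ are nonnegative whenever $\varrho,\varrho'\in[1/C_0,C_0]$.

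For $p\in\R^{U_0}$, let
\[
\Phi^V_\theta(p):=v\,p_\theta^+\,\frac{\sum_{\theta'}p_{\theta'}^+}{\sum_{\theta'}v'p_{\theta'}^+},
\]
with $\Phi^V=0$ if $p^+=0$, and define $\Phi^\Lambda$ in the same way with $\lambda$ in place of $v$. These maps are Lipschitz, being positively homogeneous functions of $p^+$ that are smooth on the simplex. With the convention $0/0=0$, consider the finite system
\begin{equation}\label{ode}
\frac d{dt}\sum_if_i\,p^i_\theta=\sum_i\frac{\Phi^V_\theta(p^i)\,\mathsf A_if+\Phi^\Lambda_\theta(p^i)\,\mathsf J_if}{\mu^i_t},\qquad p^i_\theta(s)=\int\beta_i\,dp_\theta(s),
\end{equation}
required for all $f$ and $\theta$. It is globally Lipschitz, so it has a unique solution on $[s,s']$.

This solution is nonnegative. Indeed, $\Phi^V_\theta(p)$ and $\Phi^\Lambda_\theta(p)$ are multiples of $p_\theta^+$ by numbers in $[1/C_0,C_0]$, so $dp^i_\theta/dt\ge0$ wherever $p^i_\theta\le0$. The sum $\sum_\theta p^i_\theta$ then solves a linear system with bounded coefficients, which $\mu^i_t$ also solves by \eqref{gridfp}. Hence $\sum_\theta p^i_\theta(t)=\mu^i_t$.

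Let $\pi_{h,i}(\theta):=p^i_\theta/\mu^i_t$, taken uniform if $\mu^i_t=0$. Then \eqref{ode} reads
\begin{equation}\label{ode2}
\frac d{dt}\sum_if_i\,p^i_\theta=\sum_i\Big(\pi^V_{h,i}(\theta)\,\mathsf A_if+\pi^\Lambda_{h,i}(\theta)\,\mathsf J_if\Big).
\end{equation}

\emph{Step 2: compactness.}
For $x\in Q_i$, put
\[
\pi_h(t,x):=\pi_{h,i},\qquad \mu_h(t,x):=\frac{\mu^i_t}h,\qquad g_h(t,x):=\frac1h\int_{Q_i}a\,d\mu_t,
\]
and extend these functions by their end values. Then $\mu_h\to\mu$ and $g_h\to a\mu$ in $L^2_{\rm loc}$. Given $\varphi:U_0\to\R$, let
\[
u_h(t,x):=\sum_{j\le i}\sum_\theta\varphi(\theta)\,p^j_\theta(t),\qquad x\in Q_i .
\]
Taking $f_j={\bf 1}_{\{j\le i\}}$ in \eqref{ode2} shows that, away from the ends of the grid,
\[
\nabla^-_hu_h=\mu_h\,\pi_h(\varphi),\qquad \partial_tu_h=\tfrac12\nabla^+_h\big(g_h\,\pi^V_h(\varphi)\big)+r_h,
\]
where $\nabla_h^\pm$ are the forward and backward difference quotients. The remainder comes from the drifts and the jumps, and on $Q_i$ it satisfies
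\[
|r_h|\le\|\varphi\|_\infty\left(\frac1h\int_{Q_i\cup Q_{i+1}}(|b|+|c|)\,d\mu_t+K\right).
\]
It is therefore bounded in $L^2_{\rm loc}$. By Lemma~\ref{divcurl} and Proposition~\ref{compact}, a subsequence of $\pi_h$ converges in $M$-measure to some $\pi$.

\emph{Step 3: the limit.}
Take $f\in C_c^\infty(\R)$ and $f_i=f(ih)$. Then $\mathsf Sf$ and its first two derivatives converge uniformly to those of $f$, with supports in a fixed compact set. Up to $o(1)$, the right-hand side of \eqref{ode2} equals
\[
\int\Big(\pi_h^V(\theta)\,\A_tf+\pi_h^\Lambda(\theta)\,cf'+\mathsf S\big[\pi^\Lambda_{h,\cdot}(\theta)\big]\,(\J_tf-cf')\Big)\,d\mu_t .
\]
The function $\mathsf S[\pi^\Lambda_{h,\cdot}(\theta)]$ is a convex combination of the translates of $\pi^\Lambda_h(\theta)$ by $0$ and $\pm h$. Since translations act continuously on $\mu$ and $\pi^\Lambda(\theta)\mu$ in $L^1$, it also converges to $\pi^\Lambda(\theta)$ in $L^1(M)$.

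The measures $\sum_ip^i_\theta(t)\,\delta_{ih}$ have constant mass. They are tight, because their sum over $\theta$ converges to $\mu_t$. By \eqref{ode2} they converge for every $t$ to a weakly continuous curve $p_\theta(t)$ with the prescribed initial value, which satisfies a) and
\[
\frac d{dt}\int f\,dp_\theta(t)=\int\big(\pi^V(\theta)\,\A_tf+\pi^\Lambda(\theta)\,\J_tf\big)\,d\mu_t=\int\mathcal L^\theta_tf\,dp_\theta(t).\qedhere
\]
\end{proof}

A factor is called \emph{simple} if there is a partition $0=t_0<\dots<t_l=T$ such that, on each interval $(t_k,t_{k+1}]$, it equals an $\F_{t_k}\otimes\D_{t_k}$-measurable random variable $\Theta_k$ with finitely many values.

\begin{prop}[Simple factors]\label{simple}
Every simple factor has a calibrated solution.
\end{prop}

\begin{proof}
We start from $X_0=\xi$ and extend the solution one interval at a time, by the gluing construction of Yamada and Watanabe \cite{yw}. Suppose that it is given on $[0,t_k]$. Apply Proposition~\ref{frozen} on $[t_k,t_{k+1}]$ with
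\[
p_\theta(t_k):=\overline\PP\big(\Theta_k=\theta,\ X_{t_k}\in\cdot\,\big).
\]
The coefficients of $\mathcal L^\theta$ satisfy (A). For each $\theta$ of positive probability, the superposition principle gives a solution $X^\theta$ of the martingale problem for $\mathcal L^\theta$, with marginals $p_\theta(t)/\overline\PP(\Theta_k=\theta)$. Its diffusion coefficient is positive, so its continuous martingale part is driven by a Brownian motion $B^\theta$ of its own filtration, started at time $t_k$.

Let $\Gamma_\theta(x,\mathbf b,\cdot)$ be a regular conditional law of $X^\theta$ given $(X^\theta_{t_k},B^\theta)=(x,\mathbf b)$, and put $\widetilde B:=B-B_{t_k}$. Given $\omega$ and the path of $X$ up to $t_k$, we draw its continuation from $\Gamma_{\Theta_k}(X_{t_k},\widetilde B,\cdot)$.

The process $\widetilde B$ is independent of $(\Theta_k,X_{t_k})$. Given $\Theta_k=\theta$, the pair $(X,\widetilde B)$ therefore has the law of $(X^\theta,B^\theta)$, and
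\[
\overline\PP(\Theta_k=\theta,\ X_t\in\cdot\,)=p_\theta(t).
\]
This gives (ii) in Definition~\ref{def}. It also shows that $R^V_t$ and $R^\Lambda_t$ are the two multipliers in $\mathcal L^{\Theta_k}_t$, evaluated at $X_t$.

The increments of $B^\theta$ after $t$ are independent of $(X^\theta,B^\theta)$ up to $t$. For events up to time $t$, the kernel $\Gamma_\theta(x,\mathbf b,\cdot)$ thus depends on $\mathbf b$ only up to time $t$, outside a null set. This gives (i).

For (iii), let $t_k\le s<t\le t_{k+1}$. Let $\zeta$ be bounded and $\F_s\otimes\D_{t_k}$-measurable, and let $\Xi$ be a bounded functional of $X$ on $[t_k,s]$. Integrating out the continuation of $X$, we can write
\[
\overline\E\big[\zeta\,\Xi\,(Y_t-Y_s)\big]=\overline\E\big[\zeta\,e^{i\gamma B_{t_k}}H_{\Theta_k}(X_{t_k},\widetilde B)\big].
\]
Here $H_\theta(X^\theta_{t_k},B^\theta)$ is the conditional expectation, given $(X^\theta_{t_k},B^\theta)$, of $\Xi(X^\theta)$ times the corresponding martingale increment of $(X^\theta,B^\theta)$. The martingale property shows that $H_\theta$ has mean zero with respect to the Brownian increments after $s$. The increments of $B$ after $s$ are independent of $\F_s\otimes\D_{t_k}$, so the expectation above is zero. Hence $Y$ is a martingale.
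\end{proof}

\begin{theorem}[Exact calibration]\label{thm}
Assume (A). Every factor $\Theta=(V,\Lambda)$ satisfying (F) has a calibrated solution. In particular, under \eqref{only}, equation \eqref{main}--\eqref{ratios} has a weak solution such that $X_t$ and $X^*_t$ have the same law for all $t\in[0,T]$.
\end{theorem}

\begin{proof}
\emph{Step 1: approximation by simple factors.}
Divide $[0,T]$ into $2^n$ equal intervals. For $f\in L^1([0,T])$, let $\Pi_nf$ be zero on the first interval, and on each other interval the average of $f$ over the preceding one. The operators $\P i_n$ have norm at most one and converge strongly to the identity, hence uniformly on compact subsets of $L^1$. Let $\rho_n$ round a number up to the grid $\{1/n,2/n,\dots,n\}$, with value $n$ above $n$. The factor
\[
\Theta^n=(V^n,\Lambda^n):=\big(\rho_n(\Pi_nV),\,\rho_n(\Pi_n\Lambda)\big)
\]
is simple. Let $\PP_n$ be a calibrated solution for it, given by Proposition~\ref{simple}. We write $\E_n$ for its expectation and $R^V_n$, $R^\Lambda_n$ for the ratios \eqref{ratios}. Let $\pi_n(t,x)$ be the law of $\Theta^n_t$ given $X_t=x$ under $\PP_n$, and let $m^V_n:=m^V(\pi_n)$, $m_n^\Lambda:=m^\Lambda(\pi_n)$.

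Both $V^n$ and $\Lambda^n$ lie between $\rho_n(\Pi_n\underline V)$ and $\rho_n(\Pi_n\overline V)$, which converge to $\underline V>0$ and $\overline V$ in $L^1(dt\otimes\PP)$. Under $dt\otimes\PP_n$, the variables $V^n,\Lambda^n$ are therefore uniformly integrable, and their laws are tight in $(0,\infty)$. So $(\pi_n)$ satisfies the tightness hypothesis of Proposition~\ref{compact}.

\emph{Step 2: uniform integrability and tightness.}
We claim that for every $k\in L^1(M)$,
\begin{equation}\label{ui}
R^V_n\,k(t,X_t)\ \text{ and }\ R^\Lambda_n\,k(t,X_t)\ \text{ are uniformly integrable under }dt\otimes\PP_n .
\end{equation}
By the conditional Markov inequality,
\[
M(m_n^V<\varepsilon)\le2\,(dt\otimes\PP_n)(V^n<2\varepsilon),
\]
which tends to zero with $\varepsilon$, uniformly in $n$. Let $H_n:=\{m_n^V<\varepsilon\}\cup\{|k|>L\}$. Since $\E_n[R^V_n\mid X_t]=1$, the integral of $R_n^V|k|$ over $\{(t,X_t)\in H_n\}$ is $\int_{H_n}|k|\,dM$. This is uniformly small for small $\varepsilon$ and large $L$. On the complement, $R^V_n|k|\le LV^n/\varepsilon$. The argument for $\Lambda$ is the same, and \eqref{ui} follows.

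Apply \eqref{ui} to $a$, $b$, $c$ and $\int|y|\,\nu^*(\cdot,dy)$. The expected bracket of $X^c$ and the expected variation of $X-X^c$ are bounded. Over stochastic intervals of length $\delta$, they tend to zero with $\delta$, uniformly in $n$. By Aldous' criterion \cite{aldous}, the laws of $X$ under $\PP_n$ are tight in $\DD$, and their limit points have no fixed time of discontinuity.

By (F), the image of a compact subset of $\DD$ under $\bx\mapsto\Theta_\cdot(\omega,\bx)$ is compact in $L^1$. Hence $\|\Theta^j-\Theta\|_{L^1}\to0$ uniformly on compact subsets of $\DD$, for a.e.\ $\omega$. This norm is at most $C(1+\|\overline V\|_{L^1})$, which is $\PP$-integrable. With tightness, we obtain
\begin{equation}\label{close}
\lim_{j\to\infty}\ \sup_n\ \E_n\left[\int_0^T|\Theta^j_t-\Theta_t|\,dt\right]=0 .
\end{equation}

\emph{Step 3: convergence of the conditional laws.}
Fix $j$ and a bounded Lipschitz function $\varphi$. On an open interval $I$ of the $j$-th partition, $Z:=\varphi(\Theta^j_t)$ does not depend on $t$ and is known at the left end of $I$. For $t\in I$, set
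\begin{gather*}
u_n(t,x):=\E_n\big[Z\,{\bf 1}_{\{X_t\le x\}}\big],\qquad F_n(t,x):=\E_n[Z\mid X_t=x],\\
G_n(t,x):=\E_n[ZR^V_n\mid X_t=x],\qquad G^\Lambda_n(t,x):=\E_n[ZR^\Lambda_n\mid X_t=x].
\end{gather*}
All four functions are bounded by $\|\varphi\|_\infty$. For smooth $f$ with $f'$ of compact support, It\^o's formula gives
\[
\frac d{dt}\,\E_n[Zf(X_t)]=\int\big(G_n\,\A_tf+G_n^\Lambda\,\J_tf\big)\,d\mu_t .
\]
In the sense of distributions, this means that
\[
\partial_xu_n=\mu F_n,\qquad \partial_tu_n=\tfrac12\partial_x(a\mu G_n)+r_n,
\]
where
\[
r_n(t,x)=-(bG_n+cG_n^\Lambda)\mu+\iint G^\Lambda_n(t,x')\big({\bf 1}_{\{x'+y\le x\}}-{\bf 1}_{\{x'\le x\}}\big)\,\nu^*(t,x',dy)\,\mu_t(dx').
\]
We have $|r_n|\le\|\varphi\|_\infty\big((|b|+|c|)\mu+K\big)$, which is in $L^2_{\rm loc}$. By Lemma~\ref{divcurl}, the sequences $(F_n,G_n)$ built from any two functions $\varphi,\varphi'$ are compensated on each interval $I$, hence on $(0,T)$.

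On the other hand,
\[
\int\Big(|F_n-\pi_n(\varphi)|+|G_n-\pi^V_n(\varphi)|\Big)\,dM\le\E_n\left[\int_0^T(1+R^V_n)\,\big|\varphi(\Theta^j_t)-\varphi(\Theta^n_t)\big|\,dt\right].
\]
By \eqref{ui} and \eqref{close}, the right-hand side tends to zero as $j,n\to\infty$. The remark after Definition~\ref{comp} shows that Proposition~\ref{compact} applies to $(\pi_n)$. Along a subsequence, therefore,
\begin{equation}\label{mconv}
m^V_n\to m^V,\qquad m^\Lambda_n\to m^\Lambda\qquad\text{in $M$-measure},
\end{equation}
for some Borel functions $m^V,m^\Lambda$ of $(t,x)$ with values in $(0,\infty)$.

\emph{Step 4: the limit.}
Along a further subsequence, $\PP_n$ converges stably to a measure $\overline\PP=\PP(d\omega)\kappa(\omega,d\bx)$, which satisfies (ii) in Definition~\ref{def}. Let $\Xi$ be a bounded continuous function of finitely many values of $X$ up to time $t$. The conditional expectations of $\Xi$ given $\omega$ under $\PP_n$ are $\F_t$-measurable, and they converge weakly in $L^2(\PP)$ to $\int\Xi\,d\kappa$. This proves (i).

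Fix $\alpha,\gamma$ and consider the vector-valued function
\[
z_n:=\big(1/m^V_n,\ 1/m^\Lambda_n,\ a,\ \psi^\A,\ \psi^\J\big)
\]
of $(t,x)$. By \eqref{mconv}, it converges in $M$-measure to the corresponding function $z$. Let $\Xi(\omega,\bx)$ be bounded, measurable and $\overline\PP$-a.s.\ continuous in $\bx$. Let $\chi(t,\omega,x)$ be bounded, measurable and continuous in $x$. We claim that, for continuous $H$ with compact support,
\begin{multline}\label{limit}
\E_n\left[\Xi\int_0^T\chi(t,\omega,X_t)\,H\big(\Theta^n_t,z_n(t,X_t)\big)\,dt\right]\\
\longrightarrow\overline\E\left[\Xi\int_0^T\chi(t,\omega,X_t)\,H\big(\Theta_t,z(t,X_t)\big)\,dt\right].
\end{multline}
By \eqref{close}, we may replace $\Theta^n$ by $\Theta$. Under every $\PP_n$ and under $\overline\PP$, the pair $(t,X_t)$ has distribution $M$. We may thus replace $z_n$ by $z$, and then $z$ by a bounded continuous function close to it in $M$-measure, with a uniformly small error. After these replacements the time integral is continuous in $\bx$ by (F), and \eqref{limit} follows from stable convergence. By truncation, \eqref{limit} extends to every continuous $H$ for which the variables $H(\Theta^n_t,z_n(t,X_t))$ are uniformly integrable. By \eqref{ui}, this covers
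\[
R^V_n,\qquad R^\Lambda_n,\qquad R^V_n\psi^\A,\qquad R^\Lambda_n\psi^\J,\qquad \sqrt{R^V_na}.
\]

For bounded continuous $f$ we have $\E_n\int_0^Tf(t,X_t)R^V_n\,dt=\int f\,dM$. In the limit,
\[
\overline\E\left[\int_0^Tf(t,X_t)\,\frac{V_t}{m^V(t,X_t)}\,dt\right]=\int f\,dM .
\]
Hence $\overline\E[V_t\mid X_t]=m^V(t,X_t)$ for a.e.\ $t$, and likewise $\overline\E[\Lambda_t\mid X_t]=m^\Lambda(t,X_t)$.

Finally, let $Y^n$ be the $\PP_n$-martingale \eqref{Y} associated with $\Theta^n$. Let $\Xi$ be the product of a bounded $\F_s$-measurable variable and a bounded continuous function of finitely many values of $X$ up to time $s$. By \eqref{limit}, we can pass to the limit in $\E_n[\Xi\,(Y^n_t-Y^n_s)]=0$, which gives $\overline\E[\Xi\,(Y_t-Y_s)]=0$. Thus $Y$ is a martingale under $\overline\PP$, and (iii) holds.
\end{proof}

\section{Application to local stochastic volatility models}\label{s4}

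We now state the result in its financial form, for discounted prices.

\begin{cor}\label{cor}
Let $\sigma^*:[0,T]\times(0,\infty)\to(0,\infty)$ be Borel and bounded away from zero on compact sets, with $\sigma^*(t,s)^2\le K(1+|\log s|)$. Let $S^*$ be a positive weak solution of
\[
dS^*_t=\sigma^*(t,S^*_t)\,S^*_t\,dB_t,\qquad S^*_0=s_0>0 .
\]
Let $V$ be progressively measurable and a.e.\ positive, with $\E\int_0^TV_t\,dt<\infty$. Then, on a non-anticipative extension of the probability space, there is a solution of
\[
dS_t=\sigma^*(t,S_t)\sqrt{\frac{V_t}{\E[V_t\mid S_t]}}\;S_t\,dB_t,\qquad S_0=s_0,
\]
such that $S_t$ and $S^*_t$ have the same law for all $t\in[0,T]$. If $S^*$ is a martingale, then so is $S$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm} to $X^*=\log S^*$, with $a(t,x)=\sigma^*(t,e^x)^2$, $b=-a/2$, $\J=0$ and $\Lambda=1$, and set $S=e^X$. It\^o's formula gives the equation. The process $S$ is a positive local martingale with $\E[S_t]=\E[S^*_t]$, which proves the last assertion.
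\end{proof}

\subsubsection*{Examples}

In the first three examples, $W$ is an $(\F_t)$-Brownian motion with any correlation in $[-1,1]$ with $B$.

\medskip
\noindent\emph{Heston factor.} Let
\[
dV_t=k(\bar v-V_t)\,dt+\eta\sqrt{V_t}\,dW_t,\qquad V_0,k,\bar v,\eta>0 .
\]
For each $t>0$, the variable $V_t$ is a multiple of a noncentral chi-square variable with a positive number of degrees of freedom. It is almost surely positive, and its mean is bounded in $t$. Corollary~\ref{cor} applies whether or not the Feller condition holds.

\medskip
\noindent\emph{Lognormal and rough factors.} Let
\[
V_t=v_0(t)\exp\left(\int_0^tk(t-s)\,dW_s-\frac12\int_0^tk(s)^2\,ds\right),
\]
with $k\in L^2([0,T])$ and $v_0$ positive and integrable. Since $\E[V_t]=v_0(t)$, Corollary~\ref{cor} applies. A constant kernel gives the SABR variance, and an exponential kernel gives the Bergomi model. The kernel $k(t)=\eta t^{H-1/2}$ gives the rough Bergomi model of \cite{bfg}, for every $H>0$ and $\eta>0$.

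\medskip
\noindent\emph{Path-dependent volatility.} Let $V^0$ be one of the factors above, and let $f$ be continuous and bounded between two positive constants. Then
\[
V_t=V^0_t\,f\left(X_t,\ \sup_{s\le t}X_s,\ \int_0^te^{-(t-s)}X_s\,ds\right)
\]
satisfies (F). Indeed, convergence in $\DD$ implies convergence of the three arguments for a.e.\ $t$. Theorem~\ref{thm} thus applies to path-dependent models of the kind proposed in \cite{guyon}.

\medskip
\noindent\emph{Models with jumps.} Suppose that $\int e^y\,\nu^*(t,x,dy)$ is bounded, and take
\[
b=-\frac a2,\qquad c=-\int_\R(e^y-1)\,\nu^*(\cdot,dy).
\]
Both $\A$ and $\J$ annihilate $e^x$, so $e^X$ is a local martingale for every calibrated solution. The choice $\Lambda=1$ keeps the jump intensity of the target. The choice $\Lambda=V$ runs the whole generator on a stochastic clock.

\medskip
\noindent\emph{Fake Brownian motions.} Take $a=1$, $b=0$, $\J=0$, $\xi=0$, and let $V$ be any positive integrable $\F_0$-measurable random variable. We obtain a continuous martingale with the marginals of Brownian motion and with $d\langle X\rangle_t=V\,dt/\E[V\mid X_t]$. This removes the conditions on the values of $V$ from the construction of \cite{jz}.

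This example also shows that positivity cannot be dropped from \eqref{only}. If $\PP(V=0)>0$, then $X$ stays at zero on that event, and $X_t$ cannot be Gaussian.

\appendix
\section{Appendix}

The first lemma is a one-dimensional estimate of Krylov type.

\begin{lemma}[Density]\label{density}
Under (A), the measure $M$ has a density in $L^2([0,T]\times[-L,L])$ for every $L>0$.
\end{lemma}

\begin{proof}
Let $k_\varepsilon$ be an even mollifier supported in $[-\varepsilon,\varepsilon]$, with $\varepsilon\le1$. Put $\eta_\varepsilon:=k_\varepsilon*k_\varepsilon$ and $\phi_\varepsilon:=-\eta_\varepsilon*e^{-|\cdot|}$. Then $|\phi_\varepsilon|\le1$, $|\phi'_\varepsilon|\le1$ and $\phi''_\varepsilon=2\eta_\varepsilon+\phi_\varepsilon$. Using the forward equation for smooth functions in each variable, we get
\begin{align*}
\frac d{dt}\iint\phi_\varepsilon(x-x')\,\mu_t(dx)\mu_t(dx')\ge{}&2\iint a(t,x)\,\eta_\varepsilon(x-x')\,\mu_t(dx)\mu_t(dx')\\
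&-C\int(a+|b|+|c|+K)\,d\mu_t .
\end{align*}
After integration in time, this shows that
\[
\int_0^T\!\!\int_\R\big(k_\varepsilon*(a\mu_t)\big)\,(k_\varepsilon*\mu_t)\,dx\,dt
\]
is bounded uniformly in $\varepsilon$. Since $a$ is bounded below on $[0,T]\times[-L-1,L+1]$, the functions $k_\varepsilon*\mu_t$ are bounded in $L^2([0,T]\times[-L,L])$. It remains to let $\varepsilon\to0$.
\end{proof}

The second lemma is a form of the div--curl lemma \cite{murat,tartar} that allows for difference quotients. We write
\[
\nabla^\pm_hf(x):=\pm\frac{f(x\pm h)-f(x)}h\quad\text{for }h>0,\qquad \nabla^\pm_0:=\partial_x .
\]

\begin{lemma}[Div--curl]\label{divcurl}
Let $h_n\ge0$ tend to zero, and let $\mu_n\to\mu$ and $g_n\to a\mu$ in $L^2_{\rm loc}(I\times\R)$. Let $F_n,G_n,u_n$ be uniformly bounded functions, and let $r_n$ be bounded in $L^2_{\rm loc}(I\times\R)$. Assume that on each compact set, for $n$ large,
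\begin{equation}\label{system}
\nabla^-_{h_n}u_n=\mu_nF_n,\qquad \partial_tu_n=\tfrac12\nabla^+_{h_n}(g_nG_n)+r_n .
\end{equation}
If $h_n>0$, assume also that $u_n(t,\cdot)$ is constant on the cells of a grid of mesh $h_n$. Let $F'_n,G'_n,u'_n,r'_n$ satisfy the same conditions. Then $(F_n,G_n)$ and $(F'_n,G'_n)$ are compensated.
\end{lemma}

\begin{proof}
Take a subsequence on which $F_n,G_n,F'_n,G'_n$ have weak-$*$ limits $F,G,F',G'$ in $L^\infty(M)$. Put $p_n:=\mu_nF_n$ and $q_n:=\frac12g_nG_n$. These converge weakly in $L^2_{\rm loc}$ to $p:=\mu F$ and $q:=\frac12a\mu G$. The same notation is used with primes.

Let $\tilde u_n(t,x):=\int_0^1u_n(t,x-\tau h_n)\,d\tau$. Then $\partial_x\tilde u_n=p_n$, and $\tilde u_n-u_n=O(h_n)$ in $L^2_{\rm loc}$. By \eqref{system}, $\tilde u_n$ is locally bounded in $L^2_tH^1_x$ and $\partial_t\tilde u_n$ is locally bounded in $L^2_tH^{-1}_x$. By the Aubin--Lions lemma \cite{simon}, along a further subsequence $u_n\to u$ and $u_n'\to u'$ strongly in $L^2_{\rm loc}$. We may also assume that $r_n\to r$ and $r'_n\to r'$ weakly. The limits satisfy $\partial_xu=p$ and $\partial_tu=\partial_xq+r$, and similarly with primes.

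Let $\phi\in C_c^\infty(I\times\R)$. The product rule for $\partial_t(u_nu_n')$ and summation by parts give
\begin{align*}
\iint\phi\,(q_np'_n+p_nq'_n)={}&\iint\partial_t\phi\;u_nu'_n+\iint\phi\,(r_nu'_n+r'_nu_n)\\
&-\iint\nabla^-_{h_n}\phi\;\Big(q_n\,u'_n(t,x-h_n)+q'_n\,u_n(t,x-h_n)\Big).
\end{align*}
When $h_n=0$, this is the usual product rule in $L^2_tH^1_x\cap H^1_tH^{-1}_x$. The same identity, with $h_n=0$, holds for the limits. Each term on the right is a product of a weakly and a strongly convergent sequence. Hence the left-hand side converges to $\iint\phi\,(qp'+pq')$. Since $g_n\mu_n\to a\mu^2$ in $L^1_{\rm loc}$, we conclude that
\[
\iint\phi\,a\mu^2\,(G_nF'_n+F_nG'_n)\longrightarrow\iint\phi\,a\mu^2\,(GF'+FG').
\]
As $a\mu>0$ $M$-a.e., this identifies every weak-$*$ limit point of $G_nF'_n+F_nG'_n$ in $L^\infty(M)$.
\end{proof}

\end{document}
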